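# Sparse Certificates for Vertex Connectivity in Directed Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $G$ be a directed graph (digraph) with $n$ vertices. Two vertices are $k$-vertex-connected if there are $k$ internally vertex-disjoint paths from each of them to the other. A *$k$-certificate* of $G$ is a spanning subgraph that has the same $j$-vertex-connected pairs as $G$ for every $j\le k$. We determine, up to logarithmic factors, how many edges a $k$-certificate needs:

- Every digraph has a $k$-certificate with $O(k^2 n\log n\log\log n)$ edges, and one can be computed in polynomial time. The previous bound was $O(k4^k n\log n)$.
- For every $n\ge 6k^2$, there is a digraph whose $k$-certificates all have at least $k^2n/4$ edges.

The optimal size is therefore $\widetilde\Theta(\min\{k^2n,n^2\})$. This is about $k$ times the optimal size for undirected graphs. The upper bound follows from a structural theorem: in any digraph, only $O(k^2 n\log n\log\log n)$ edges have the property that their failure changes the $j$-vertex-connected pairs for some $j\le k$.

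## 1 Introduction

We ask how many edges of a digraph are needed to preserve its pairwise vertex connectivity. We begin with the definitions. Let $G=(V,E)$ be a digraph with $n$ vertices and without loops or parallel edges. For distinct vertices $x$ and $y$, let $\kappa(x,y)$ be the maximum number of internally vertex-disjoint paths from $x$ to $y$. We call $x$ and $y$ *$k$-vertex-connected* if $\kappa(x,y)\ge k$ and $\kappa(y,x)\ge k$. For nonadjacent vertices, this means that they remain strongly connected after any $k-1$ other vertices fail.

A spanning subgraph $H$ of $G$ is a *$k$-certificate* if $\min\{k,\kappa(x,y),\kappa(y,x)\}$ has the same value in $H$ as in $G$ for all pairs $x,y$. An edge $e$ is *$k$-critical* if $G\setminus e$ is not a $k$-certificate of $G$. The $1$-critical edges are the strong bridges, and there are at most $2n-2$ of them [11].

For undirected graphs the question was settled in the early 1990s. A certificate with at most $kn$ edges always exists and can be found in linear time [5, 16]. In digraphs, the requirement must be symmetric in $x$ and $y$, since preserving reachability alone can take $\lfloor n^2/4\rfloor$ edges. Even with symmetry, linear bounds were known only in special cases. Mader [15] proved that $O(kn)$ edges suffice when the whole digraph is $k$-vertex-connected. For arbitrary digraphs, $O(n)$ edges suffice when $k=2$ [7, 8].

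There are two natural approaches for general $k$. One can preserve the paths from and to a single root with $O(kn)$ edges [14], but repeating this for every root gives no saving. Alternatively, one can preserve the strongly connected components of $G\setminus F$ for every set $F$ of fewer than $k$ failures. This gives $O(k4^kn\log n)$ edges [10]. That approach cannot avoid an exponential factor, because preserving the components under $f$ failures can require $\Omega(2^fn)$ edges [2].

**Our results.** We prove the following bounds.

- Every digraph has $O(k^2n\log n\log\log n)$ $k$-critical edges (Theorem 5.5). Hence every inclusion-minimal $k$-certificate has at most this many edges, and one can be found in polynomial time (Theorem 6.1).
- Some digraphs need $\Omega(\min\{k^2n,n^2\})$ edges in every $k$-certificate (Theorem 7.1 and Corollary 7.2).

Thus the dependence on $k$ is quadratic. In particular, the undirected bound of $O(kn)$ fails for digraphs, and for $k\ge\sqrt n$ some digraphs need $\Omega(n^2)$ edges. The upper bound also extends Mader's theorem to arbitrary symmetric connectivity requirements (Corollary 6.2).

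Our two bounds differ by a factor of $O(\log n\log\log n)$, which we have not removed. For constant $k$, the upper bound of [10] is smaller than ours by a factor of $\log\log n$.

**Related work.** Georgiadis, Italiano and Parotsidis [8] gave a certificate with $O(n)$ edges that preserves the $2$-vertex-connected components, and also the strongly connected components after any single failure. Multiple failures were studied by Baswana, Choudhary and Roditty [2] for a single source, and by Chakraborty and Choudhary [3] for all pairs.

The closest work to ours is by Hoppenworth, Saranurak and Wang [10]. They showed that $O(f4^fn\log n)$ edges preserve the strongly connected components under $f$ edge or vertex failures. They also studied certificates for edge connectivity, where they obtained a second bound of $O(n\sqrt{kn})$. Lee and Fan [12] showed that the factor $\log n$ in the fault-tolerant bound is necessary for every fixed $f\ge2$. Chen et al. [4] study directed certificates in terms of the independence number, and Anand, Saranurak and Wang [1] give an oracle for strong connectivity under a constant number of failures. For $k$-certificates of general digraphs, we know of no earlier near-linear bound polynomial in $k$, and of no lower bound above $\Omega(kn)$.

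**Key ideas.** A critical edge $e$ lies in a minimum cut from some vertex $s$ to some vertex $t$, and there are at least as many return paths from $t$ to $s$. Suppose that $e$ is redundant among the edges leaving its tail, and also among the edges entering its head, and that the two redundancies are caused by disjoint vertex sets. We show that these sets yield a cut that is too small for the return paths. To make the sets disjoint, we order the vertices by a hierarchy of strongly connected subgraphs and confine each set with $\widetilde O(k)$ edges.

The main obstacle is that $s$ and $t$ have unbounded capacity for their own paths but unit capacity for all other paths. We color the vertices with $O(k)$ random colors and raise the capacity of one color at a time. Treating each pair of colors separately would lead to a bound cubic in $k$. We arrange instead that the test at the tail depends only on the color of $t$, and the test at the head only on the color of $s$. The two costs then add.

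Several ingredients come from earlier work. The hierarchy is that of Long, Pettie and Saranurak [13], whose directed version appears in [10]. Minimal minimum cuts are central to the algorithms of [9] and to Lovász's rooted theorem [14]. We take such cuts relative to a tangle, in the spirit of [17]. The random choice of high-capacity terminals follows Chuzhoy and Khanna [6]. Apart from Menger's theorem, our proofs are self-contained.

**Organization of the paper.** Section 2 introduces the split graph and the hierarchy. Section 3 shows how to rule out critical edges, and Section 4 studies the cuts at one level of the hierarchy. Section 5 counts the critical edges. Section 6 constructs the certificate, Section 7 proves the lower bound, and Section 8 lists open problems.

## 2 Preliminaries

We fix $G$ and $k\ge1$, and write *critical* for $k$-critical. Logarithms are to base $2$.

### 2.1 Vertex-splitting, cuts and witnesses

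The *split graph* $\widehat G$ has vertex set $\widehat V=\{x^-,x^+ : x\in V\}$. For each $x\in V$ it has the edge $(x^-,x^+)$, called the *link* of $x$. For each $(x,y)\in E$ it has the *ordinary* edge $(x^+,y^-)$, which we identify with $(x,y)$.

For $X,Y\subseteq\widehat V$, let $E(X,Y)$ be the set of edges of $\widehat G$ with tail in $X$ and head in $Y$. Put $\delta(X)=E(X,\widehat V\setminus X)$ and $d(X)=|\delta(X)|$. By Menger's theorem,
$$\kappa(x,y)=\min\{d(X): x^+\in X,\ y^-\notin X\}.\tag{1}$$
Let $p(X,Y)$ be the number of edges between $X\setminus Y$ and $Y\setminus X$, in either direction. Counting edges gives
$$d(X\cap Y)+d(X\cup Y)+p(X,Y)=d(X)+d(Y).\tag{2}$$

**Property 2.1.** *For every critical edge $e$, there are distinct $s,t\in V$ and a set $W\subseteq\widehat V$ such that*
$$s^+\in W,\qquad t^-\notin W,\qquad e\in\delta(W),\qquad d(W)=\kappa(s,t)\le\min\{k,\kappa(t,s)\}.$$

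*Proof.* For some $s$ and $t$, deleting $e$ lowers $\kappa(s,t)$ below the original value of $\min\{k,\kappa(s,t),\kappa(t,s)\}$. It lowers $\kappa(s,t)$ by at most one, so $\kappa(s,t)\le\min\{k,\kappa(t,s)\}$ in $G$. Let $W$ attain the minimum in (1) for $s$ and $t$ in $\widehat G\setminus e$. ∎

We fix one such *witness* $(s,t,W)$ for each critical edge, and call $s$ its *source* and $t$ its *target*. Whenever we consider a critical edge $e=(u,v)$, the endpoints $u$ and $v$ are vertices of $\widehat G$, and $(s,t,W)$ denotes the witness of $e$. Note that $\delta(W)$ contains neither the link of $s$ nor the link of $t$.

Reversing all edges and exchanging each $x^-$ with $x^+$ turns $\widehat G$ into the split graph of the reverse of $G$. There, $(t,s,\widehat V\setminus W)$ is a witness for the reverse of $e$. So every definition and lemma has a *mirror* version, in which tails and heads are exchanged, as are sources and targets. A superscript $R$ marks mirror objects. We always regard their edges as edges of $\widehat G$.

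**Lemma 2.2.** *At most $k$ critical edges have a given tail $u$ and a given target $t$. Two of them have the same source $s$ only if $u=s^+$.*

*Proof.* Among the sets that contain $u$ and not $t^-$, let $M$ be inclusion-minimal subject to minimizing $d$. Let $e=(u,v)$ be critical with target $t$. Then $d(M)\le d(W)\le k$. By (1), $d(W\cup M)\ge d(W)$, so (2) gives $d(W\cap M)\le d(M)$. Hence $M\subseteq W$ and $e\in\delta(M)$. This proves the first claim.

A maximum family of edge-disjoint paths from $s^+$ to $t^-$ uses every critical edge with source $s$ and target $t$. The vertex $u$ has in-degree one. So if $u\ne s^+$, the family uses at most one edge leaving $u$. ∎

### 2.2 A hierarchy of strongly connected subgraphs

Through Section 5, we assume that $n>k^2$, and we put $L=\lceil\log(n/k^2)\rceil$.

We build a hierarchy of subsets of $\widehat V$, with root $\widehat V$. A set with at most $2k^2$ vertices is a *leaf*. A larger set $S$ is *internal*. For an internal set $S$, choose a minimum-size set $F_S$ of edges of $\widehat G[S]$ such that every strongly connected component of $\widehat G[S]\setminus F_S$ has at most $|S|/2$ vertices. These components are the children of $S$. Each vertex lies in at most $L$ internal sets.

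**Lemma 2.3.** *Let $S$ be internal and let $X\subseteq\widehat V$. One of the sets $X$ and $\widehat V\setminus X$ is incident to at most $d(X)$ edges of $F_S$.*

*Proof.* Let $Y$ be one of the two sets with $|Y\cap S|\le|S|/2$. Obtain $F'$ from $F_S$ by removing the edges incident to $Y$ and then adding the edges of $\delta(X)$ that lie in $\widehat G[S]$.

No cycle of $\widehat G[S]\setminus F'$ meets both $Y$ and its complement. So each strongly connected component of this graph lies in $Y\cap S$ or in a child of $S$, and has at most $|S|/2$ vertices. Hence $|F'|\ge|F_S|$, and at most $d(X)$ edges were removed. ∎

Order the children of each internal set $S$ so that all edges of $\widehat G[S]\setminus F_S$ between different children go forward. Order each leaf arbitrarily. This defines a linear order $<$ on $\widehat V$ in which every set of the hierarchy is an interval.

**Lemma 2.4.** *Let $u$ and $v$ lie in different leaves.*

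*(a) If $u>v$ and $(u,v)$ is an edge, then $(u,v)\in F_S$ for some internal set $S$ containing $u$ and $v$.*

*(b) If $u'\le u<v\le v'$, then every walk from $v'$ to $u'$ contains an edge of $F_S$ for some internal set $S$ containing $u$ and $v$.*

*Proof.* Let $S_0$ be the smallest set of the hierarchy that contains $u$ and $v$. Part (a) holds with $S=S_0$.

For (b), let $z$ be the last vertex of the child of $S_0$ that contains $u$, and let $z'$ be the successor of $z$. The walk has an edge $(x,y)$ with $x\ge z'$ and $y\le z$. By (a), this edge belongs to $F_S$ for some $S$ containing $x$ and $y$. Since $S$ is an interval, it contains $z$ and $z'$. Hence $S\supseteq S_0$. ∎

## 3 Ruling out critical edges

In this section we describe when an edge is redundant at its tail, and we show that a critical edge cannot be redundant at both ends for disjoint reasons.

Let $A$ be a set of ordinary edges with a common tail $u$. Let $\Gamma$ be a set of edges, and let $w$ assign a positive integer weight to every edge. For $Z\subseteq\widehat V$, define:

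- $a(Z)$, the number of edges of $A$ with head in $Z$;
- $b(Z)$, the total weight of the edges with tail in $Z$ that leave $Z$ or belong to $\Gamma$.

We say that $Z$ *overflows* for $(A,\Gamma,w)$ if $a(Z)>b(Z)$. An overflowing set is *minimal* if none of its proper subsets overflows.

**Lemma 3.1.** *Let $Z$ be a minimal overflowing set for $(A,\Gamma,w)$.*

*(a) Every vertex of $Z$ is reachable in $\widehat G\setminus\Gamma$ from the head of an edge of $A$.*

*(b) Let $e=(u,v)\in A$ be critical, with $v\in Z$ and $u\notin Z$. Suppose that all edges of $\delta(W)$ have weight one. Let $D$ consist of $E(Z\cap W,Z\setminus W)$ together with the edges of $A$ whose head is in $Z\setminus W$. Then $D\subseteq\delta(W)$,*
$$w\big(E(Z\setminus W,\widehat V\setminus Z)\big)<|D|,\tag{3}$$
*and $t^-\in Z$. If the link of $t$ has weight greater than $k$, then also $t^+\in Z$.*

*Proof.* (a) Let $Z_0$ be the set of vertices reachable in $\widehat G[Z]\setminus\Gamma$ from the heads of $A$ that lie in $Z$. Then $a(Z_0)=a(Z)$. Every edge counted by $b(Z_0)$ is also counted by $b(Z)$. So $Z_0$ overflows, and $Z_0=Z$.

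(b) Since $u\in W$, we have $D\subseteq\delta(W)$. Since $v\in Z\setminus W$, the set $Z\cap W$ is a proper subset of $Z$ and does not overflow. Therefore
$$a(Z\setminus W)>b(Z)-b(Z\cap W)\ge w\big(E(Z\setminus W,\widehat V\setminus Z)\big)-|E(Z\cap W,Z\setminus W)|.$$
The two parts of $D$ are disjoint because $u\notin Z$. This gives (3).

Adding $Z$ to $W$ removes all of $D$ from the cut, and adds only edges of $E(Z\setminus W,\widehat V\setminus Z)$. So $d(W\cup Z)<d(W)=\kappa(s,t)$, and (1) forces $t^-\in Z$.

Finally, suppose that $t^+\notin Z$. Then the link of $t$ lies in $E(Z\setminus W,\widehat V\setminus Z)$. By (3), its weight is less than $|D|\le k$. ∎

**Corollary 3.2.** *Let $u\notin Y\subseteq\widehat V$. At most $d(Y)$ critical edges $(u,v)$ satisfy $v\in Y$ and $t^-\notin Y$.*

*Proof.* Let $A$ be the set of these edges. Take $\Gamma=\emptyset$ and unit weights. If $|A|>d(Y)$, then $Y$ contains a minimal overflowing set $Z$. This set contains the head of some edge of $A$. By Lemma 3.1(b), that edge has $t^-\in Z\subseteq Y$, a contradiction. ∎

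The next lemma uses the return paths from $t$ to $s$.

**Lemma 3.3.** *Let $e=(u,v)$ be critical. Let $Z\ni v$ be a minimal overflowing set for $(A,\Gamma,w)$, where the edges of $A$ have tail $u$. Let $Z'\ni u$ be a minimal overflowing set in the mirror sense for $(A',\Gamma',w')$, where the edges of $A'$ have head $v$. Suppose that:*

- *$A\cap A'=\{e\}$;*
- *both $w$ and $w'$ equal one on $\delta(W)$;*
- *the link of $t$ has $w$-weight greater than $k$, and the link of $s$ has $w'$-weight greater than $k$.*

*Then $Z\cap Z'\ne\emptyset$.*

*Proof.* Suppose that $Z$ and $Z'$ are disjoint. Then $u\notin Z$ and $v\notin Z'$, so Lemma 3.1(b) and its mirror both apply. They give $t^+\in Z$ and $s^-\in Z'$. They also give sets $D,D'\subseteq\delta(W)$ with
$$|E(Z\setminus W,\widehat V\setminus Z)|\le|D|-1,\qquad |E(\widehat V\setminus Z',Z'\cap W)|\le|D'|-1.$$
Here $D'$ consists of $E(Z'\cap W,Z'\setminus W)$ together with the edges of $A'$ whose tail is in $Z'\cap W$.

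An edge of $D\cap D'$ has its head in $Z$ and its tail in $Z'$. As these sets are disjoint, the edge belongs to both $A$ and $A'$. So $|D\cap D'|\le1$.

Let $Y=(W\cup Z)\setminus Z'$. An edge leaving $Y$ is of one of three kinds:

1. Its tail is in $Z\setminus W$. Then it lies in $E(Z\setminus W,\widehat V\setminus Z)$.
2. Its tail is in $W\setminus Z'$ and its head is in $W$. Then it lies in $E(\widehat V\setminus Z',Z'\cap W)$.
3. Its tail is in $W\setminus Z'$ and its head is outside $W\cup Z$. Then it lies in $\delta(W)\setminus(D\cup D')$.

Consequently,
$$d(Y)\le(|D|-1)+(|D'|-1)+d(W)-|D\cup D'|\le d(W)-1<\kappa(t,s).$$
But $t^+\in Y$ and $s^-\notin Y$, which contradicts (1). ∎

## 4 Small cuts at one level of the hierarchy

Call an internal set $S$ *thin* if $|F_S|\le3k$, and *thick* otherwise. In this section we fix a thick set $S$. We omit the subscript $S$ when it is clear from the context.

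The *guard* $g_S(X)$ of a set $X\subseteq\widehat V$ consists of $\delta(X)$ and the edges of $F_S$ incident to $X$. A walk that starts in $X$ and avoids $g_S(X)$ stays in $X$ and uses no edge of $F_S$.

Call $X$ *small* if $d(X)\le k$ and $X$ is incident to at most $k$ edges of $F_S$. A small set need not be contained in $S$. Its guard has at most $2k$ edges.

A critical edge has *out-type* at $S$ if its set $W$ is small. Otherwise it has *in-type*, and by Lemma 2.3 the set $\widehat V\setminus W$ is small in the mirror sense.

A vertex $x\in\widehat V$ is *covered* if it lies in a small set. In that case, let $\rho(x)$ be the minimum of $d(X)$ over the small sets $X$ that contain $x$. A small set containing $x$ that attains this minimum is *optimal for $x$*. Fix an inclusion-minimal optimal set $M_S(x)$.

**Lemma 4.1.**

*(a) If $X$ and $Y$ are small and $d(X\cup Y)\le k$, then $X\cup Y$ is small. The same holds for $X\cap Y$.*

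*(b) If $X$ is optimal for some vertex and $x\in X$, then $M(x)\subseteq X$.*

*Proof.* (a) The claim for $X\cap Y$ is immediate. Suppose that $X\cup Y$ is not small. By Lemma 2.3, its complement is incident to at most $k$ edges of $F_S$. So are $X$ and $Y$. Then $|F_S|\le3k$, although $S$ is thick.

(b) Let $X$ be optimal for $y$. By (a), $d(X\cup M(x))\ge\rho(y)=d(X)$. By (2), $d(X\cap M(x))\le\rho(x)$. Hence $X\cap M(x)$ is optimal for $x$, and it equals $M(x)$ by minimality. ∎

**Lemma 4.2.** *Let $e=(u,v)$ be a critical edge of out-type with $v\in M(u)$.*

*(a) We have $u\in M(s^+)$.*

*(b) If the link of $t$ is not in $\delta(M(u))$, then $t^+$ is covered and $s^-\in M(t^+)$.*

*Proof.* Both $u$ and $s^+$ are covered, since they lie in $W$.

(a) Write $M=M(s^+)$. By (1), $d(W\cap M)\ge d(W)$. So (2) gives
$$d(W\cup M)+p(W,M)\le\rho(s^+).$$
By Lemma 4.1(a), $W\cup M$ is optimal for $s^+$ and $p(W,M)=0$. By Lemma 4.1(b), $M(u)\subseteq W\cup M$, and so $v\in M\setminus W$. Since $u\in W$ and $p(W,M)=0$, we have $u\in M$.

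(b) Since $v\in M(u)\setminus W$, Lemma 4.1(b) shows that $W$ is not optimal for $u$. Thus $\rho(u)<d(W)$.

Suppose that $t^-\notin M(u)$. Then $d(W\cup M(u))\ge d(W)$ by (1), so $d(W\cap M(u))\le\rho(u)$ by (2). This gives $M(u)\subseteq W$, a contradiction. So $t^-\in M(u)$, and the hypothesis gives $t^+\in M(u)$. Hence $t^+$ is covered, and
$$d(M(t^+))\le\rho(u)<d(W)\le\kappa(t,s).$$
By (1), $s^-\in M(t^+)$. ∎

Sets with few outgoing edges can overlap in complicated ways. The following ordering lets us assign each vertex to just one of them.

**Lemma 4.3.** *Any family of sets $X\subseteq\widehat V$ with $d(X)\le q$ can be ordered as $X_1,\dots,X_r$ so that, for every $i$,*
$$d\big(X_i\cap(X_1\cup\dots\cup X_{i-1})\big)\le2q.$$

*Proof.* By induction, it suffices to choose the last set. For a member $X$, let $P(X)$ be the set of its vertices that lie in no other member. The sets $P(X)$ are disjoint.

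An edge that enters $P(X)$ from another member $X'$ belongs to $\delta(X')$. Over all $X$, there are at most $qr$ such edges. So some $P(X)$ receives at most $q$ of them. Every edge leaving $X\setminus P(X)$ is one of these edges or belongs to $\delta(X)$. Put this $X$ last. ∎

## 5 Counting the critical edges

We proceed in three steps. First we color the vertices so that at least half of the critical edges are well behaved. Next we discard a few edges at each vertex, so that the endpoints of each remaining edge are assigned to a common set at every level. Finally we use Lemma 3.3 to count what remains.

### 5.1 Coloring the vertices

Put $\ell=\lceil\log L\rceil+2$. Let $\chi$ be a coloring of $V$ with $16k$ colors. The link of a vertex gets the color of that vertex.

Let $S$ be thick, and let $y,z\in V$. We say that $y$ *sees* $z$ if $y^+$ is covered and the link of $z$ belongs to $g_S(M_S(y^+))$. Each vertex sees at most $2k$ vertices.

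Let $R_S(y)$ be the smallest set that contains $y$ and contains every vertex of color $\chi(y)$ seen by one of its members. We call $y$ *tame* at $S$ if $y^+$ is covered and $|R_S(y)|\le\ell$. For tame $y$, define
$$N_S(y)=\bigcup\{M_S(z^+): z\in R_S(y),\ z^+\text{ covered}\}.$$

**Lemma 5.1.** *Let $y$ be tame at $S$ and have color $c$. Write $N=N_S(y)$.*

*(a) If $x\in N$, then $M(x)\subseteq N$.*

*(b) We have $d(N)\le k\ell$. The guard $g(N)$ has at most $2k\ell$ edges, and at most $\ell$ of them are links of color $c$.*

*(c) If $z$ has color $c$, $z^+$ is covered, and $z^-\in N$, then $z^+\in N$.*

*Proof.* Part (a) follows from Lemma 4.1(b). For (b), note that $N$ is a union of at most $\ell$ small sets, and that $g(N)$ is contained in the union of their guards. Every link of color $c$ in these guards belongs to a vertex of $R_S(y)$.

For (c), let $z^-\in M(x^+)$ with $x\in R_S(y)$. If $z^+\notin M(x^+)$, then $x$ sees $z$. So $z\in R_S(y)$, and $z^+\in M(z^+)\subseteq N$. ∎

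Call a critical edge $e=(u,v)$ *good* if it satisfies the following conditions.

- **(G1)** No link in $\delta(W)$ has color $\chi(s)$ or $\chi(t)$.
- **(G2)** For each thick set $S$ containing $u$ and $v$: if $e$ has out-type at $S$, then $s$ is tame at $S$. If $e$ has in-type at $S$, then $t$ is tame at $S$ in the mirror sense.
- **(G3)** If $u\ne s^+$, then no other critical edge with tail $u$ and target $t$ has a source of color $\chi(s)$. If $v\ne t^-$, then no other critical edge with head $v$ and source $s$ has a target of color $\chi(t)$.

**Lemma 5.2.** *For some coloring, at least half of the critical edges are good.*

*Proof.* Choose the colors independently and uniformly at random. Fix a critical edge $e$.

The set $\delta(W)$ has at most $k$ links, and none of them belongs to $s$ or $t$. So (G1) fails with probability at most $2k/(16k)=1/8$. By Lemma 2.2 and its mirror, (G3) also fails with probability at most $1/8$.

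Suppose that $e$ has out-type at $S$, so that $s^+$ is covered. Explore $R_S(s)$ by breadth-first search. When a vertex is processed, reveal the colors of the vertices that it sees.

If $|R_S(s)|>\ell$, then processing the first $\ell$ vertices finds at least $\ell$ new vertices of color $\chi(s)$. At most $2k\ell$ new colors are revealed during these steps. Hence
$$\Pr\big[|R_S(s)|>\ell\big]\le\binom{2k\ell}{\ell}(16k)^{-\ell}\le(\mathrm e/8)^\ell\le2^{-\ell}.$$
The case of in-type is the mirror image. At most $L$ thick sets contain $u$, so (G2) fails with probability at most $L2^{-\ell}\le1/4$. Thus $e$ is good with probability at least $1/2$. ∎

From now on we fix such a coloring.

### 5.2 Grouping the endpoints of an edge

Let $S$ be thick and let $c$ be a color. Consider the sets $N_S(y)$, over all vertices $y$ of color $c$ that are tame at $S$. Order them by Lemma 4.3, with $q=k\ell$. For $x\in\widehat V$, let $X_{S,c}(x)$ be the first of these sets that contains $x$, if there is one.

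**Lemma 5.3.** *Let $S$ be thick and let $u\in S$. We can discard at most $67k^2\ell$ good edges with tail $u$ so that every remaining good edge $e=(u,v)$ has the following properties.*

*(a) If $u$ is covered, then $v\in M_S(u)$.*

*(b) If $v\in S$ and $e$ has out-type at $S$, then for $c=\chi(s)$ the sets $X_{S,c}(u)$ and $X_{S,c}(v)$ exist, are equal, and contain $M_S(u)$.*

*Proof.* If $u$ is not covered, no edge with tail $u$ has out-type, and we discard nothing. So assume that $u$ is covered.

First discard the edges in $\delta(M(u))$, of which there are at most $k$. This ensures (a). Also discard the edges whose target has its link in $\delta(M(u))$. By Lemma 2.2, there are at most $k^2$ of these.

Next, consider a color $c$ for which $X_c(u)$ exists. Let $Y_c$ be the intersection of $X_c(u)$ with the union of the earlier sets of color $c$. Then $u\notin Y_c$ and $d(Y_c)\le2k\ell$. Discard the good edges $(u,v)$ with
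$$\chi(s)=c,\qquad v\in Y_c,\qquad t^+\notin Y_c.$$

By Corollary 3.2, at most $2k\ell$ of these edges have $t^-\notin Y_c$. For each of the others, the link of $t$ lies in $\delta(Y_c)$, which leaves at most $2k\ell$ choices for $t$. Fix one such $t$. By (G3), either there is at most one of these edges with target $t$, or all of them satisfy $u=s^+$. The second case can occur for only one color $c$, and it gives at most $k$ edges for each $t$ by Lemma 2.2. In total, we have discarded at most
$$k+k^2+16k\cdot4k\ell+2k\ell\cdot k\le67k^2\ell$$
edges.

Now let $e=(u,v)$ be a remaining edge as in (b), and let $c=\chi(s)$. By (G2), $s$ is tame. By Lemma 4.2(a), $u\in M(s^+)\subseteq N_S(s)$. So $X_c(u)$ exists. By Lemma 5.1(a), it contains $M(u)$, and hence $v$.

It remains to show that $v\notin Y_c$. Suppose otherwise. Since $e$ was not discarded, $t^+\in Y_c$. So $t^+$ lies in a set $N$ that precedes $X_c(u)$. We deduce three facts in turn:

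1. $s^-\in M(t^+)\subseteq N$, by Lemmas 4.2(b) and 5.1(a).
2. $s^+\in N$, by Lemma 5.1(c).
3. $u\in M(s^+)\subseteq N$, by Lemmas 4.2(a) and 5.1(a).

This contradicts the choice of $X_c(u)$ as the first set containing $u$. ∎

We apply Lemma 5.3 and its mirror to every thick set and each of its vertices. The mirror version discards edges with head $v$. For the remaining edges of in-type with both ends in $S$, it gives
$$M^R_S(v)\subseteq X^R_{S,\chi(t)}(v)=X^R_{S,\chi(t)}(u).$$
Ordinary edges have $n$ possible tails and $n$ possible heads. So at most $134k^2\ell Ln$ edges are discarded in this step.

### 5.3 Scanning the remaining edges

In the following unions, $S$ ranges over the internal sets that contain the vertex in question, and undefined terms are omitted. For a tail $u$, a head $v$ and a color $c$, put
$$\Gamma(u)=\bigcup_{S\text{ thin}}F_S\ \cup\bigcup_{S\text{ thick}}g_S(M_S(u)),\qquad
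\Gamma(u,c)=\Gamma(u)\cup\bigcup_{S\text{ thick}}g^R_S\big(X^R_{S,c}(u)\big),$$
$$\Gamma^R(v)=\bigcup_{S\text{ thin}}F_S\ \cup\bigcup_{S\text{ thick}}g^R_S(M^R_S(v)),\qquad
\Gamma^R(v,c)=\Gamma^R(v)\cup\bigcup_{S\text{ thick}}g_S\big(X_{S,c}(v)\big).$$

Let $w_c$ give weight $k+1$ to the links of color $c$, and weight one to all other edges. We have $|\Gamma(u)|\le3kL$, and the weights of any one edge, summed over all colors, total at most $17k$. By the mirror of Lemma 5.1(b), each additional guard in $\Gamma(u,c)$ has $w_c$-weight at most $3k\ell$. Since $\ell\ge2$,
$$\sum_c w_c(\Gamma(u,c))\le17k\cdot3kL+16k\cdot3k\ell L\le74k^2\ell L.\tag{4}$$
The same bound holds for $\Gamma^R(v,c)$.

We discard two more kinds of edges:

- the edges with both ends in one leaf, of which there are at most $2k^2n$;
- the edges $(u,v)$ that belong to $\Gamma(u)\cup\Gamma^R(v)$, of which there are at most $6kLn$.

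Let $B$ be the set of good edges that have not been discarded.

Every edge $e=(u,v)\in B$ has $u<v$. Indeed, if $u>v$, then Lemma 2.4(a) gives $e\in F_S$ for some $S$ containing $u$ and $v$. If $S$ is thin, or if $e$ has out-type at $S$, then $e\in\Gamma(u)$. Otherwise $e\in\Gamma^R(v)$. In each case $e$ was discarded.

We now make two greedy passes over $B$.

1. For each tail $u$ and color $c$, consider the edges of $B$ with tail $u$ and a target of color $c$. Scan them in decreasing order of their heads, starting with $A=\emptyset$. If no set overflows for $(A\cup\{e\},\Gamma(u,c),w_c)$, then *keep* $e$ and add it to $A$.
2. For each head $v$ and color $c$, consider the edges of $B$ that were not kept in the first pass and have head $v$ and a source of color $c$. Scan them in increasing order of their tails. Keep edges by the mirror rule, using $\Gamma^R(v,c)$ and $w_c$.

The set $\widehat V$ does not overflow at the end of a scan. So the scan for $u$ and $c$ keeps at most $w_c(\Gamma(u,c))$ edges, and similarly in the second pass. By (4), the two passes keep at most $148k^2\ell Ln$ edges.

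**Lemma 5.4.** *Every edge of $B$ is kept.*

*Proof.* Suppose that $e=(u,v)\in B$ is kept in neither pass. Let $A$ consist of $e$ and the edges kept before $e$ in its first scan. There is a minimal overflowing set $Z$ for $(A,\Gamma(u,\chi(t)),w_{\chi(t)})$. No set overflows for $A\setminus\{e\}$, so $v\in Z$.

In the same way, the second scan gives a set of edges $A'$ and a minimal overflowing set $Z'\ni u$, in the mirror sense, for $(A',\Gamma^R(v,\chi(s)),w_{\chi(s)})$.

No edge is kept in both passes, so $A\cap A'=\{e\}$. By (G1), both weight functions equal one on $\delta(W)$. Lemma 3.3 therefore gives a vertex $x\in Z\cap Z'$. By Lemma 3.1(a), its mirror, and the scanning orders, there are:

- an edge $(u,v')\in B$ with $v'\ge v$, and a walk $P$ from $v'$ to $x$ that avoids $\Gamma(u,\chi(t))$;
- an edge $(u',v)\in B$ with $u'\le u$, and a walk $Q$ from $x$ to $u'$ that avoids $\Gamma^R(v,\chi(s))$.

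By Lemma 2.4(b), $P$ or $Q$ contains an edge of $F_S$ for some internal set $S$ containing $u$ and $v$. We show that this is impossible.

*Case 1: $S$ is thin.* Both walks avoid $F_S$, by the definitions of $\Gamma(u)$ and $\Gamma^R(v)$.

*Case 2: $S$ is thick and $e$ has out-type at $S$.* Lemma 5.3(a), applied to $(u,v')$, gives $v'\in M_S(u)$. The walk $P$ avoids $g_S(M_S(u))$. So it uses no edge of $F_S$, and $x\in M_S(u)$. By Lemma 5.3(b), $x\in X_{S,\chi(s)}(v)$. The walk $Q$ avoids the guard of this set, so it uses no edge of $F_S$ either.

*Case 3: $S$ is thick and $e$ has in-type at $S$.* We follow the walks backward. The mirror of Lemma 5.3(a) gives $u'\in M^R_S(v)$. The walk $Q$ avoids $g^R_S(M^R_S(v))$. So it uses no edge of $F_S$, and $x\in M^R_S(v)\subseteq X^R_{S,\chi(t)}(u)$. The walk $P$ avoids the mirror guard of the last set, so it uses no edge of $F_S$ either. ∎

Every good edge has now been either discarded or kept. Hence the number of good edges is at most
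$$134k^2\ell Ln+2k^2n+6kLn+148k^2\ell Ln\le300k^2\ell Ln.$$
Together with Lemma 5.2, this gives our main theorem.

**Theorem 5.5.** *Let $G$ be a digraph with $n>k^2$ vertices, and let $L=\lceil\log(n/k^2)\rceil$. Then $G$ has at most*
$$600\,k^2\,n\,L\,(\lceil\log L\rceil+2)$$
*$k$-critical edges.*

If $n\le k^2$, then $G$ has fewer than $k^2n$ edges altogether. So every digraph has $O(k^2n\log n\log\log n)$ $k$-critical edges.

## 6 Sparse certificate

Theorem 5.5 holds for every digraph. We can therefore apply it to the output of a greedy algorithm, without computing the hierarchy or the coloring.

**Algorithm GreedyCertificate**

1. Set $H=G$.
2. For each edge $e$ of $G$, in any order: if $H\setminus e$ is a $k$-certificate of $G$, set $H=H\setminus e$.
3. Return $H$.

**Theorem 6.1.** *Every inclusion-minimal $k$-certificate of a digraph with $n$ vertices has $O(k^2n\log n\log\log n)$ edges. Algorithm GreedyCertificate computes one in polynomial time.*

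*Proof.* If $H$ is an inclusion-minimal $k$-certificate of $G$, then every edge of $H$ is $k$-critical in $H$. So Theorem 5.5, applied to $H$, gives the bound.

Deleting edges never increases $\kappa$. Hence an edge that fails the test in Step 2 would also fail it at any later time, and the output is inclusion-minimal. Each test takes $O(n^2)$ maximum flow computations. ∎

The same argument bounds the size of minimal networks with symmetric requirements.

**Corollary 6.2.** *Let $r(x,y)=r(y,x)\le k$ be integer requirements on the pairs of $n$ vertices. Let $H$ be an inclusion-minimal digraph with $\kappa(x,y)\ge r(x,y)$ for all distinct $x$ and $y$. Then $H$ has $O(k^2n\log n\log\log n)$ edges.*

*Proof.* Deleting any edge of $H$ makes some $\kappa(x,y)$ smaller than $r(x,y)$. In $H$, we have $r(x,y)\le\min\{k,\kappa(x,y),\kappa(y,x)\}$. So every edge of $H$ is $k$-critical. ∎

## 7 A quadratic lower bound

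We now show that the factor $k^2$ is necessary. The construction has about $k/2$ hubs. Each hub can carry only one path destined for another hub, so most vertices need a separate bundle of about $k/2$ edges for every hub.

**Theorem 7.1.** *For all $k\ge1$ and $n\ge6k^2$, there is a digraph with $n$ vertices in which every $k$-certificate has at least $k^2n/4$ edges.*

*Proof.* Let $h=\lceil k/2\rceil$. Take vertices $t_1,\dots,t_h$, and pairwise disjoint sets $A_1,B_1,\dots,A_h,B_h$ of $k$ further vertices each. Let $U$ be the set of remaining vertices. Then
$$|U|=n-h(2k+1)\ge n-3k^2\ge n/2.$$
For each $j$, add all edges from $t_j$ to $A_j$, from $A_j$ to $U$, from $U$ to $B_j$, and from $B_j$ to $t_j$.

Each $u\in U$ is $k$-vertex-connected to each $t_j$, by the paths through $B_j$ and through $A_j$. So a $k$-certificate $H$ contains $k$ internally vertex-disjoint paths from $u$ to $t_j$.

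A path that starts with an edge into $B_i$, where $i\ne j$, has $t_i$ as an internal vertex. Hence at most $h-1$ of the $k$ paths start in this way. It follows that $H$ has at least $k-h+1$ edges from $u$ to $B_j$. Symmetrically, it has at least $k-h+1$ edges from $A_j$ to $u$.

Summing over $u$ and $j$, we find that $H$ has at least
$$2|U|\,h\,(k-h+1)\ge k^2n/4$$
edges. ∎

**Corollary 7.2.** *In the worst case, a smallest $k$-certificate of a digraph with $n$ vertices has $\Omega(\min\{k^2n,n^2\})$ edges and $O(\min\{k^2n\log n\log\log n,\ n^2\})$ edges.*

*Proof.* A $k$-certificate is also a $k'$-certificate for every $k'\le k$. For $n\ge6$, apply Theorem 7.1 with $k'=\min\{k,\lfloor\sqrt{n/6}\rfloor\}$. The upper bound is Theorem 6.1. ∎

## 8 Conclusions

We have shown that preserving the pairwise vertex connectivity of a digraph up to $k$ takes $\widetilde\Theta(\min\{k^2n,n^2\})$ edges in the worst case. This lies strictly between the linear dependence on $k$ in undirected graphs and the exponential dependence needed to preserve the strongly connected components under every failure set.

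Several questions remain. First, is the right bound $\Theta(\min\{k^2n,n^2\})$, with no logarithmic factors? The lower bound of [12] concerns individual failure sets and does not apply to $k$-certificates. Second, our construction takes polynomial time but is far from linear. Can a certificate of comparable size be computed in time $\widetilde O(\mathrm{poly}(k)\,m)$, where $m$ is the number of edges? Finally, Lemma 2.2 relies on unit vertex capacities. What is the optimal dependence on $k$ when vertices have arbitrary integer capacities?
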